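\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title[Differentiability of the quenched rate function]{Differentiability of the quenched rate function of random walks in space-time random environments}
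\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the quenched large deviation rate function of a random walk in an iid space-time random environment on $\Z^d$ is continuously differentiable in the interior of its domain. The result holds in every dimension and at every strength of disorder, and the law of the environment need not have a density. The same proof shows that the shape function of a lattice directed polymer has no corners at any positive temperature. In continuous space such statements are proved by shearing, which the lattice does not allow. We instead insert a single time slice into the environment. The mean effect of this operation on the free energy is known exactly, and we show that the effect is local. Inserting slices at low density then changes the velocity at no first order cost.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
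\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) theory of random growth begins with a Taylor expansion. A growth model has a deterministic limit shape, and the derivatives of this shape determine the characteristic directions and the nonlinearity of the KPZ equation. For lattice models with iid weights, subadditivity gives a convex limit but no smoothness. Even the existence of the first derivative is a longstanding problem; see \cite{ADH,Com} for background. We settle it, in every dimension, for random walks in space-time random environments (RWRE) and for directed polymers at positive temperature.

Fix $d\ge1$ and a finite set of steps $\cR\subset\Z^d$ whose convex hull $U$ has nonempty interior $U^\circ$. Let $\omega_{t,x}$, for $t\ge0$ and $x\in\Z^d$, be iid copies of a random probability vector $\omega=(\omega(e))_{e\in\cR}$. A walker at $x$ at time $t$ jumps to $x+e$ with probability $\omega_{t,x}(e)$. Write $\mathsf P^\omega(n,y)$ for the quenched probability that a walker started at $0$ is at $y$ at time $n$.

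\begin{ass}\label{a:rwre}
(i) For some $a>0$ we have $\E[\omega(e)^{-a}]<\infty$ for all $e\in\cR$. (ii) If $h\in\R^\cR$ and $h\cdot\omega$ is almost surely constant, then all entries of $h$ are equal.
\end{ass}

For nearest neighbor walks on $\Z$, (ii) just says that the environment is random. If $v\in U^\circ$ and $y_n$ are reachable sites with $y_n/n\to v$, then the limits
\begin{equation}\label{e:Iq}
I_q(v):=-\lim_{n\to\infty}\frac1n\log\mathsf P^\omega(n,y_n),\qquad
\Lambda_q(\lambda):=\lim_{n\to\infty}\frac1n\log\sum_y e^{\lambda\cdot y}\mathsf P^\omega(n,y)
\end{equation}
exist almost surely, and are deterministic and convex. The \textbf{quenched rate function} $I_q$ is at least the annealed rate function $I_a$, defined in the same way from $\E\mathsf P^\omega(n,y)$.

Das, Drillick and Parekh \cite{DDP} showed for $d=1$ that $\log\mathsf P^\omega(n,y)$ is governed by the KPZ equation when $y$ deviates from the mean by order $n^{3/4}$. For deviations of order $n$ they single out the case of general weights as open. One expects Tracy--Widom fluctuations around $-nI_q(v)$ there, with constants expressed through derivatives of $I_q$. Our main result shows that the first of these derivatives exists.

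\begin{thm}\label{t:main}
Under Assumption \ref{a:rwre}, for every $d\ge1$, the function $I_q$ is continuously differentiable on $U^\circ$ and $\Lambda_q$ is strictly convex on $\R^d$.
\end{thm}

\begin{thm}[Directed polymers]\label{t:poly}
Let $p$ be a probability vector on $\cR$ with positive entries and let $\beta>0$. Let $\eta_{t,x}$ be iid and nonconstant, with $\E e^{s\beta\eta_{0,0}}<\infty$ for all $s$ in a neighborhood of $[0,1]$. Then for every $d\ge1$ the shape function
\[
v\mapsto\lim_{n\to\infty}\frac1n\log\sum_{\gamma_0=0,\ \gamma_n=y_n}\ \prod_{t<n}p(\gamma_{t+1}-\gamma_t)e^{\beta\eta_{t,\gamma_t}}
\]
is continuously differentiable on $U^\circ$.
\end{thm}

Both are special cases of Theorem \ref{t:gen}, which is proved in Section \ref{s:proof}.

\begin{rk}
We comment on the scope of these results.
\begin{enumerate}
\item Nothing is assumed about the strength of the disorder. The theorems cover the velocities where $I_q>I_a$, those where $I_q=I_a$, and the transition between them. The law of the environment may be purely atomic.
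\item We do not obtain a second derivative or an explicit modulus of continuity for $\nabla I_q$, and we do not prove the Tracy--Widom conjecture. We do not treat zero temperature. Assumption \ref{a:rwre} excludes atoms of $\omega(e)$ at $0$, as well as balanced environments.
\end{enumerate}
\end{rk}

Let us review earlier work. The function $I_q$ is explicit in the Beta model \cite{BC}. For $d\ge3$ it equals the analytic function $I_a$ near the mean velocity \cite{Yil}; see \cite{FJ} for polymers in weak disorder. In contrast, for uniformly elliptic nearest neighbor walks, $I_q>I_a$ at all atypical velocities if $d=1$, and at those near the mean if $d=2$ \cite{YZ}. Recent work on the tails of $\mathsf P^\omega$ includes Gaussian limits below the critical scale in all dimensions \cite{DP}, Tracy--Widom limits close to an axis \cite{GRSZ}, and a study of Dirichlet environments in higher dimensions \cite{BHL}.

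The closest results to ours are those of Bakhtin and Dow \cite{BD}, who prove differentiability for polymers in continuous space by shearing, and the recent preprint \cite{OAI}, which proves it for planar first passage percolation with Gamma weights. Differentiability at the edge of the planar percolation cone was shown in \cite{AD}. For lattice polymers with general weights it is commonly imposed as a hypothesis, for example in the theory of Busemann functions and Gibbs measures \cite{JR}.

\subsection{The cloud of extremal particles}
Let $\lfloor e^{cn}\rfloor$ independent walkers move for time $n$ in one environment, where $c>0$. By \eqref{e:Iq}, their positions divided by $n$ fill the part of $U^\circ$ where $I_q<c$ and avoid the part where $I_q>c$. The convex function $I_q$ has infimum $0$, so its gradient does not vanish on $\{I_q=c\}$. Theorem \ref{t:main} thus shows that the edge of the limiting cloud is a $C^1$ hypersurface in $U^\circ$: the disorder cannot create corners or ridges.

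\subsection{Main ideas of the proof}
Tilt the walk exponentially so that $v$ is its preferred velocity, and let $f$ be the free energy of the tilted model. Insert a fresh row of weights at time $t$ and translate all later rows by a step $e\in\cR$. The new environment is again iid. Hence the logarithm of the partition function gains $f$ on average, \emph{whichever step $e$ is used}.

Suppose that almost all of this gain can be collected by rearranging the path within a bounded window around $t$. Inserting rows at density $\e$ then produces the velocity $v+\e(e-v)$, to first order, at a loss $o(\e)$. The vectors $e-v$ positively span $\R^d$, so there is no corner at $v$. This is our substitute for the shear of \cite{BD}.

The work lies in showing that the gain is local. This could fail if many distant paths had comparable weights, as happens on a tree, since the insertion would reshuffle them. When $I_q(v)>I_a(v)$ we exclude this in three steps.
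\begin{enumerate}
\item There are rare slabs whose gain in log-weight is an arbitrarily large multiple of their cost in log-probability. The counting argument follows Kesten's pattern theorem \cite{Kes} and the comparison of time and volume used by Junk and Lacoin \cite{JL}.
\item Inserting such slabs, as in the cavity method \cite{ASS}, shows that few sites have mass close to $e^{-D}$, namely $e^{o(D)}$.
\item Resampling weights along a typical path is a reversible dynamics. It shows that two competing corridors would force exponentially many. This is in the spirit of \cite{CD,RA} and of the ratio limit argument in \cite{Kes}.
\end{enumerate}
The outcome is an averaged form of path localization; see \cite{BCh} for related results on the endpoint. When $I_q(v)=I_a(v)$ we argue directly with the size-biased environment.

\subsection*{Organization}
Section \ref{s:pre} introduces a model containing both RWRE and polymers. Section \ref{s:cav} carries out steps (1) and (2), and Section \ref{s:meet} carries out step (3). Section \ref{s:row} proves that the effect of one row is local. Section \ref{s:proof} proves the main results. A glossary is given at the end.

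\subsection*{Notations and conventions}
Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on the model and on parameters that have been fixed. Time intervals consist of integers. For a sequence $b_n$ we write $\avg_Nb_n:=N^{-1}\sum_{N<n\le2N}b_n$.

\section{The general model and preliminary estimates}\label{s:pre}

\subsection{Weights and shape functions}
Let $w_{t,x}$ be iid copies of a random vector $w=(w(e))_{e\in\cR}$ with positive entries. We call $(w_{t,x})_{x\in\Z^d}$ \emph{row $t$}. A path $\gamma$ has steps in $\cR$ and weight $\mathsf w(\gamma):=\prod_tw_{t,\gamma_t}(\gamma_{t+1}-\gamma_t)$. Let $Z(s,x;t,y)$ be the total weight of the paths from $(s,x)$ to $(t,y)$, and put
\[
Z_n(y):=Z(0,0;n,y),\qquad Z_n:=\sum_yZ_n(y),\qquad\mu_n(\gamma):=\mathsf w(\gamma)/Z_n .
\]
Given the environment, $\mu_n$ is the law of a Markov chain. We write $\mu_{n,t}$ for its marginal at time $t$.

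\begin{ass}\label{a:gen}
For some $a\in(0,1)$ we have $\E[w(e)^{1+a}+w(e)^{-a}]<\infty$ for all $e$. Moreover one of the following holds.
\begin{enumerate}
\item[(P)] No nonzero $h\in[0,\infty)^\cR$ makes $h\cdot w$ almost surely constant.
\item[(R)] $w(e)=e^{\lambda\cdot e}\omega(e)$, where $\lambda\in\R^d$ and $\omega$ satisfies Assumption \ref{a:rwre}.
\end{enumerate}
\end{ass}

This is assumed from now on. Call $(n,y)$ \emph{reachable} if $Z_n(y)>0$. For such points and $\theta\in(0,1]$, set
\[
G_0(n,y):=\E\log Z_n(y),\qquad G_\theta(n,y):=\theta^{-1}\log\E[Z_n(y)^\theta].
\]
These are superadditive in $(n,y)$, nondecreasing in $\theta$, and bounded in absolute value by $Cn$. The usual multidimensional form of Fekete's lemma (compare \cite{RAS}) gives concave functions $g_\theta$ on $U^\circ$ such that
\begin{equation}\label{e:shape}
n^{-1}G_\theta(n,y_n)\to g_\theta(v)\quad\text{whenever $(n,y_n)$ is reachable and }y_n/n\to v\in U^\circ .
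\end{equation}
We write $g:=g_0$. For the RWRE, $g=-I_q$ and $g_1=-I_a$.

\emph{Tilting} by $\lambda$ replaces $w(e)$ by $e^{\lambda\cdot e}w(e)$. It preserves Assumption \ref{a:gen} and adds $\lambda\cdot v$ to $g_\theta(v)$. By Jensen's inequality $\E\log Z_n$ is superadditive. Let $f(\lambda)$ be the limit, and hence the supremum, of $n^{-1}\E\log Z_n$ for the tilted weights. This is a convex function, and we write $f:=f(0)$.

\begin{thm}\label{t:gen}
The function $g$ is continuously differentiable on $U^\circ$, and $\lambda\mapsto f(\lambda)$ is strictly convex.
\end{thm}

We say that the weights are \textbf{centered at} $v\in U^\circ$ if $v$ maximizes $g$. This can be arranged for any $v\in U^\circ$ by a tilt. The first part of the next lemma is the standard martingale estimate, as in \cite{CSY}.

\begin{lem}\label{l:basic}
\begin{enumerate}
\item[(a)] For all reachable $(n,y)$ and $|s|\le c$, we have $\E e^{s(\log Z_n(y)-G_0(n,y))}\le e^{Cns^2}$.
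\item[(b)] If $v\in U^\circ$ maximizes $g_\theta$, then $G_\theta(n,y)\le ng_\theta(v)$ for all reachable $(n,y)$.
\item[(c)] We have $f=\lim n^{-1}\max_yG_0(n,y)$. Thus $f(\lambda)\ge g(v)+\lambda\cdot v$ for $v\in U^\circ$, with equality if and only if the weights tilted by $\lambda$ are centered at $v$.
\item[(d)] If $\gamma$ is sampled from $\mu_n$, the laws of $w_{t,\gamma_t}$, $0\le t<n$, form a tight family in $(0,\infty)^\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
Divide $Z_n(y)$, or $Z_n$, by its value with row $t$ set to $1$. The quotient is $W=\sum_{x,e}\alpha(x,e)w_{t,x}(e)$, where $\alpha$ is a probability vector independent of row $t$. By Jensen's inequality $\E[W^{\pm a}\mid\text{other rows}]\le C$. So the martingale differences of $\log Z_n(y)$, obtained by revealing one row at a time, have bounded conditional exponential moments of order $a/2$. This gives (a). For (d), note that for every Borel set $A$ and $\delta>0$,
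\[
\P(w_{t,\gamma_t}\in A)\le\P(W<\delta)+\delta^{-1}\max_e\E[w(e);w\in A],\qquad\P(W<\delta)\le C\delta^a.
\]

For (b), superadditivity gives $G_\theta(m,z)\le mg_\theta(z/m)\le mg_\theta(v)$ when $z/m\in U^\circ$. Fix one such $(m,z)$. For general $(n,y)$ the point $(kn+m,ky+z)$ is again of this kind, so $kG_\theta(n,y)+G_\theta(m,z)\le(kn+m)g_\theta(v)$. Let $k\to\infty$.

There are at most $Cn^d$ reachable sites at time $n$. Taking $s=n^{-1/2}$ in (a) therefore gives $0\le\E\log Z_n-\max_yG_0(n,y)\le C\sqrt n\log n$ for large $n$. Together with \eqref{e:shape} and (b), this proves (c).
\end{proof}

\subsection{Inserting a slab}\label{s:ins}
Fix $t\ge0$ and a reachable point $(\tau,y)$. From an environment $w^+$ define $w$ by
\[
w_{s,x}:=w^+_{s,x}\quad(s<t),\qquad w_{s,x}:=w^+_{s+\tau,x+y}\quad(s\ge t).
\]
If $w^+$ is iid, then $w$ has the same law and is independent of the deleted rows $t,\dots,t+\tau-1$. We say that $w^+$ arises from $w$ by \textbf{inserting a slab} of length $\tau$ and displacement $y$ at time $t$. Quantities computed in $w^+$ carry a superscript $+$. Keeping only the paths whose displacement across the slab is $y$, we get for $t\le n$
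\begin{equation}\label{e:ins}
Z^+_{n+\tau}\ge Z_n\sum_x\mu_{n,t}(x)K(x),\qquad K(x):=Z^+(t,x;t+\tau,x+y).
\end{equation}
Each $K(x)$ has the law of $Z_\tau(y)$. The field $K$ is independent of $w$ and has range of dependence at most $C\tau$. Telescoping gives
\begin{equation}\label{e:tel}
\lim_{N\to\infty}\avg_N\big(\E\log Z_{n+\tau}-\E\log Z_n\big)=\tau f .
\end{equation}

Given $v\in U^\circ$, write $v=\sum_eq_ee$ with all $q_e>0$ and $\sum_eq_e=1$. We fix sums $x_\tau$ of $\tau$ steps in which the frequency of each $e$ tends to $q_e$. If the weights are centered at $v$, then Lemma \ref{l:basic} gives
\begin{equation}\label{e:l1}
\E\big|\log Z_\tau(x_\tau)-\tau f\big|=o(\tau).
\end{equation}

\section{Rare slabs and a cavity estimate}\label{s:cav}

We use the following fact twice. Let $0<\alpha<\alpha'$ and $c>0$. If $\tau$ is large enough in terms of these numbers, then for every random variable $X$,
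\begin{equation}\label{e:tail}
\E e^{\alpha X}\ge e^{c\tau}\quad\Longrightarrow\quad\P(X\ge u)\ge e^{-\alpha'u}\ \text{ for some }u\ge c\tau/(2\alpha).
\end{equation}
Indeed, otherwise integration by parts gives $\E e^{\alpha X}\le e^{c\tau/2}+\alpha/(\alpha'-\alpha)$.

\begin{prop}[Fractional moments]\label{p:frac}
If $g(v)<g_1(v)$, then $g(v)<g_\theta(v)$ for every $\theta\in(0,1]$.
\end{prop}

\begin{proof}
\textbf{Step 1. Reduction to a free endpoint.} Suppose that $g_{\theta_0}(v)=g(v)$ for some $\theta_0>0$. Tilt so that $v$ maximizes $g_{\theta_0}$. Then $v$ also maximizes $g$, so $f=g(v)$.

Let $\theta\in(0,1]$. The sequence $B_n(\theta):=\E Z_n^\theta$ is supermultiplicative, by concavity. The sequence $A_n(\theta):=\sum_y\E Z_n(y)^\theta$ is submultiplicative, as in \cite{CV}. Since $B_n\le A_n\le Cn^dB_n$, they have a common growth rate $\Lambda(\theta)$, and
\begin{equation}\label{e:AB}
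B_n(\theta)\le e^{n\Lambda(\theta)}\le A_n(\theta)\le Cn^dB_n(\theta).
\end{equation}
The ratio $\Lambda(\theta)/\theta$ is nondecreasing and at least $f$. It equals $f$ at $\theta_0$ by Lemma \ref{l:basic}(b), and it exceeds $f$ at $1$ because $\Lambda(1)\ge g_1(v)$. Being a supremum of continuous functions, $\Lambda$ is lower semicontinuous. So there is a largest $\theta_c\in(0,1)$ with $\Lambda(\theta_c)=\theta_cf$. We will reach a contradiction. Fix
\[
0<\theta<\theta_c<\alpha<\alpha'\le1\qquad\text{with}\qquad(d+1)(1-\theta/\alpha')\le\tfrac12 .
\]

\step{Step 2. A rare slab.} We have $\Lambda(\alpha)>\alpha f$. By \eqref{e:AB} and \eqref{e:tail}, for all large $\tau$ there are $y$ and $u\ge c\tau$ such that
\[
p:=\P\big(Z_\tau(y)\ge e^{\tau f+u}\big)\ge e^{-\alpha'u}.
\]
Markov's inequality and \eqref{e:AB} give $p\le e^{-\theta_cu}$. Put $k:=\lfloor p^{-1/(d+1)}\rfloor$. Then, for large $\tau$,
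\begin{equation}\label{e:kp}
k\ge e^{c\tau},\qquad e^{\theta u}p\ge p^{1-\theta/\alpha'}\ge(k+1)^{-1/2}.
\end{equation}
Call a site $(t,x)$ \emph{good} if $Z(t,x;t+\tau,x+y)\ge e^{\tau f+u}$. Let $\mathcal V$ be the number of reachable good sites with $t<k$. The reachable sites split into $C\tau^{d+1}$ classes within which goodness is independent. In each class the expected number of good sites is at most $Ck^{d+1}p\le C$. Hence $\|\mathcal V\|_r\le C_r\tau^{d+1}$ for every $r<\infty$.

\step{Step 3. Counting insertions.} Let $j:=2d+1$ and $k_0:=k-j\tau$. Fix times $0\le t_1<\dots<t_j<k_0$. Regard the environment of length $k$ as arising from one of length $k_0$ by inserting $j$ slabs of length $\tau$ and displacement $y$ at these times. In the shorter environment, let $\bar Z(\vec x)$ be the weight of the paths that are at $x_i$ at time $t_i$ for each $i$. Put $z_i:=(t_i+(i-1)\tau,\,x_i+(i-1)y)$. Then
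\[
Z_k^\theta\prod_i\ind\{z_i\text{ is good}\}\ge\bar Z(\vec x)^\theta\,e^{j\theta(\tau f+u)}\prod_i\ind\{z_i\text{ is good}\}.
\]
The indicators on the right are independent of each other and of $\bar Z(\vec x)$. Also $\sum_{\vec x}\E\bar Z(\vec x)^\theta\ge B_{k_0}(\theta)$. Sum over the times and over those $\vec x$ with $\bar Z(\vec x)>0$. Different choices give different tuples $(z_i)$, so
\[
\binom{k_0}{j}(e^{\theta u}p)^je^{j\theta\tau f}B_{k_0}(\theta)\le\E[Z_k^\theta\mathcal V^j]\le B_k(\theta_c)^{\theta/\theta_c}\,C\tau^{j(d+1)},
\]
where the last step is H\"older's inequality. By \eqref{e:AB} and \eqref{e:kp}, the left side is at least $ck^{j/2-d}e^{k\theta f}$ and the right side is at most $Ce^{k\theta f}\tau^{j(d+1)}$. Thus $k^{1/2}\le C\tau^{j(d+1)}$, which contradicts $k\ge e^{c\tau}$ for large $\tau$.
\end{proof}

For a finite measure $\nu$ on $\Z^d$ and an integer $D\ge0$, define
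\[
\cN_D(\nu):=\sum_x\min\{e^D\nu(x),1\}.
\]
This functional is monotone and subadditive, and $\cN_D(b\nu)\ge b\,\cN_D(\nu)$ for $b\le1$. Moreover
\begin{equation}\label{e:light}
\nu\{x:\nu(x)\le e^{-D}\}\le e^{-D}\cN_D(\nu).
\end{equation}

\begin{prop}[Cavity estimate]\label{p:cav}
Let the weights be centered at $v$, with $g(v)<g_1(v)$. For all $\theta,\e\in(0,1)$ there are arbitrarily large $D$ such that
\[
\limsup_{N\to\infty}\avg_N\max_{t\le n}\P\big(\cN_D(\mu_{n,t})\ge e^{\theta D}\big)\le\e .
\]
\end{prop}

\begin{proof}
Apply Proposition \ref{p:frac} with exponent $\theta/8$, and then \eqref{e:tail}. For all large $\tau$ we obtain $u\ge c\tau$ with $p:=\P(Z_\tau(x_\tau)\ge e^{\tau f+u})\ge e^{-\theta u/4}$. Put $D:=\lfloor u/2\rfloor$ and use \eqref{e:ins} with $y=x_\tau$.

Condition on $\mu_{n,t}$, and suppose that $\cN:=\cN_D(\mu_{n,t})\ge e^{\theta D}$. The sum
\[
S:=\sum_x\min\{e^D\mu_{n,t}(x),1\}\,\ind\{K(x)\ge e^{\tau f+u}\}
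\]
has mean $p\cN\ge e^{\theta(D-1)/2}$ and variance at most $C\tau^dp\cN$. For large $\tau$ it is therefore at least $1$ with probability at least $1/2$. In that case $\sum_x\mu_{n,t}(x)K(x)\ge e^{\tau f+u-D}\ge e^{\tau f+D}$.

In all cases the logarithm of this last sum is at least $\sum_x\mu_{n,t}(x)\log K(x)$, which is within $o(\tau)$ of $\tau f$ in $L^1$ by \eqref{e:l1}. Hence, uniformly in $n$ and $t$,
\[
\E\log Z_{n+\tau}-\E\log Z_n-\tau f\ge\tfrac D2\,\P\big(\cN_D(\mu_{n,t})\ge e^{\theta D}\big)-o(\tau).
\]
Average over $n$ using \eqref{e:tel}. Since $D\ge c\tau$, the claim follows by taking $\tau$ large.
\end{proof}

Take $\theta=1/2$ and use \eqref{e:light}. Under the same hypotheses, for every $\e>0$ there is $D$ such that
\begin{equation}\label{e:nodust}
\limsup_{N\to\infty}\avg_N\max_{t\le n}\E\big[\mu_n\{\gamma:\mu_{n,t}(\gamma_t)\le e^{-D}\}\big]\le\e .
\end{equation}

\section{Meeting of two independent paths}\label{s:meet}

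Throughout this section the weights are centered at $v$, and $g(v)<g_1(v)$. Two paths \emph{meet} at time $s$ if they are at the same site at that time.

\begin{prop}[Meeting]\label{p:meet}
Choose $n$ uniformly in $(N,2N]$ and $t$ uniformly in $[0,n]$. Then sample the environment and two independent paths from $\mu_n$. We have
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\P\big(\text{the paths do not meet during }[t,t+L]\cap[0,n]\big)=0 .
\]
\end{prop}

Fix sequences $M\to\infty$ and $N\to\infty$ with $N/4^M\to\infty$. All limits in this section are along these sequences. Choose $n$ uniformly in $(N,2N]$, $\ell$ uniformly in $\{2^{M+1},2^{M+2},\dots,2^{2M}\}$, and $t$ uniformly in $[0,n-4^M]$. Put $I:=[t,t+\ell-1]$. Sample the environment, and then independent paths $\gamma,\gamma',\gamma''$ from $\mu_n$. Let $\Q$ be the joint law.

Write $z_i:=(i,\gamma_i)$ and $e_i:=\gamma_{i+1}-\gamma_i$. The \textbf{corridor} $\cC$ is the set of paths that meet $\gamma$ during $I$, and $\rho:=\mu_n(\cC)$ is its mass. Since the sequences are arbitrary, Proposition \ref{p:meet} will follow once we show that $\rho\to1$ in probability. Note that $\rho\ge\mu_{n,t}(\gamma_t)$, so $1/\rho$ is tight by \eqref{e:nodust}.

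We will often exchange the futures of two paths at their first meeting in a given interval. On the event that they meet there, this is an involution that preserves $\mu_n\otimes\mu_n$.

\subsection{Decorrelation in the corridor}
For $i\in I$ and $e\in\cR$, let $A_{i,e}\subset\cC$ be the set of paths that visit $z_i$ and then take the step $e$.

\begin{lem}\label{l:cov}
Let $i,j$ be independent and uniform in $I$. For all $e,e'$, the covariance of $\ind_{A_{i,e}}$ and $\ind_{A_{j,e'}}$ under $\mu_n(\cdot\mid\cC)$ tends to $0$ in probability.
\end{lem}

\begin{proof}
Fix $\eta\in(0,1/4]$. Call a pair of paths \emph{bad} if they meet during $I$, but $I$ contains an interval of at least $\eta\ell$ times at which they do not meet. Let $b$ be the probability that $(\gamma,\gamma')$ is bad.

\step{Step 1. Bad pairs are rare.} A \emph{gap} is a maximal interval in $[0,n]$ without a meeting. If the pair is bad, then $I$ contains an endpoint of a gap of length at least $\eta\ell$. Each such gap accounts for at most $2\ell$ values of $t$. A gap of length $G$ therefore accounts for at most $\sum_{2^m\le G/\eta}2^{m+1}\le4G/\eta$ pairs $(\ell,t)$. The gaps have total length at most $n+1$, and there are at least $M(n+1)/2$ pairs $(\ell,t)$. Hence $b\le8/(\eta M)\to0$.

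\step{Step 2. Meeting is nearly transitive.} We claim that
\begin{equation}\label{e:trans}
\Q(\gamma',\gamma''\in\cC,\text{ and }\gamma',\gamma''\text{ do not meet during }I)\le3b .
\end{equation}
On this event, unless $(\gamma,\gamma')$ or $(\gamma,\gamma'')$ is bad, $\gamma$ meets $\gamma'$ in the second quarter of $I$ and meets $\gamma''$ in the third. Exchange the futures of $\gamma$ and $\gamma'$ at their first meeting in the second quarter. The new $\gamma'$ misses $\gamma''$ throughout the first quarter and meets it in the third, so these two paths form a bad pair. The exchange preserves the measure, which proves \eqref{e:trans}.

\step{Step 3. The covariance.} Suppose $i-t\ge\eta\ell$ and $j-i\ge\eta\ell$. Write $A=A_{i,e}$ and $A'=A_{j,e'}$, and let $\cC_0$ be the set of paths that meet $\gamma$ during $[t,i]$. Then $\E\mu_n(\cC\setminus\cC_0)\le b$. The covariance times $\rho^2$ equals $\rho\,\mu_n(A\cap A')-\mu_n(A)\mu_n(A')$. Up to an error of $2\mu_n(\cC\setminus\cC_0)$, this is
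\[
\int\ind_A(\gamma')\ind_{\cC_0}(\gamma'')\big(\ind_{A'}(\gamma')-\ind_{A'}(\gamma'')\big)\,\mu_n(d\gamma')\mu_n(d\gamma'').
\]
If $\gamma'$ and $\gamma''$ meet during $[i+1,j]$, exchanging their futures at the first such meeting changes the sign of the integrand. So only pairs in $\cC\times\cC$ that do not meet there contribute. By \eqref{e:trans} their expected mass is at most $4b$.

Thus the covariance times $\rho^2$ has $L^1$ norm at most $6b$ on the event considered, and likewise with $i$ and $j$ exchanged. The remaining pairs $(i,j)$ have probability $O(\eta)+o(1)$. Since $1/\rho$ is tight and $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Resampling along the path}
Let $\widehat\P_e(dw):=w(e)\P(dw)/\E w(e)$. A \textbf{move} picks $i$ uniformly in $I$ and replaces $w_{z_i}$ by an independent sample $\tilde w$ from $\widehat\P_{e_i}$, keeping $\gamma$ fixed. A tilde marks quantities computed after the move.

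Write $Z_n=Z^{\rm in}+Z^{\rm out}$, where $Z^{\rm in}$ is the weight of $\cC$. A move does not change the weight of any path outside $\cC$. Put
\[
X:=\log(Z^{\rm in}/Z^{\rm out})\in(-\infty,\infty],\qquad S:=\log(\tilde Z^{\rm in}/Z^{\rm in}),
\]
so that $\tilde X=X+S$. With $p_i(e):=\mu_n(A_{i,e}\mid\cC)$ we have
\begin{equation}\label{e:S}
e^S=1+\sum_ep_i(e)\Big(\frac{\tilde w(e)}{w_{z_i}(e)}-1\Big).
\end{equation}
Let $\kappa$ be the conditional law of $S$ given $(n,I,\gamma)$ and the environment. It is a random element of the space $\mathcal P(\R)$ of probability measures with the weak topology.

\begin{lem}[Stability]\label{l:stab}
The variables $S$ and $\kappa$ are tight, and the bounded Lipschitz distance between $\kappa$ and $\tilde\kappa$ tends to $0$ in probability.
\end{lem}

\begin{proof}
Let $\Gamma:=\max_e\exp|\log(\tilde w(e)/w_{z_i}(e))|$. It is tight by Lemma \ref{l:basic}(d), and $|S|\le\log\Gamma$. Hence $S$ and $\kappa$ are tight. The move multiplies the weight of a path by $1+\sum_e(\tilde w(e)/w_{z_i}(e)-1)\ind_{A_{i,e}}$. Therefore
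\[
|\tilde p_j(e')-p_j(e')|\le\Gamma^2\sum_e\big|\mathrm{Cov}_{\mu_n(\cdot\mid\cC)}(\ind_{A_{i,e}},\ind_{A_{j,e'}})\big| .
\]
For an independent uniform $j\in I$, this tends to $0$ in probability by Lemma \ref{l:cov}. Now make a second move at $j$, with the same new weight, in both the original and the modified environment. By \eqref{e:S} and tightness of the weights, the two resulting values of $S$ differ by $o(1)$ in probability. This couples $\kappa$ and $\tilde\kappa$ as required.
\end{proof}

\begin{lem}[Nondegeneracy]\label{l:nd}
For every $\e>0$ there is $c>0$ such that $\liminf\Q\big(\kappa\{|s|\ge c\}\ge c\big)\ge1-\e$.
\end{lem}

\begin{proof}
\textbf{Step 1. Reduction to sites that are not flat.} Let $V_s(x):=\sum_yZ(s,x;n,y)$ and $h_i(e):=V_{i+1}(\gamma_i+e)$. Then \eqref{e:S} reads
\begin{equation}\label{e:S2}
e^S-1=p_i\Big(\frac{\tilde w\cdot h_i}{w_{z_i}\cdot h_i}-1\Big),\qquad p_i:=\sum_ep_i(e)\ge\mu_{n,i}(\gamma_i).
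\end{equation}
Under (R), the function $u_s(x):=e^{\lambda\cdot x}V_s(x)$ satisfies $u_s(x)=\sum_e\omega_{s,x}(e)u_{s+1}(x+e)$. Given $\delta>0$, call $(s,x)$ \emph{flat} if
\[
\max_eu_{s+1}(x+e)\le(1+\delta)\min_eu_{s+1}(x+e).
\]
Under (P), no site is called flat.

Normalize $h_i$ to have maximal entry $1$. At sites that are not flat, it then lies in a compact set of vectors $h$ for which $w\cdot h$ is not almost surely constant. By compactness there is $c(\delta)>0$ such that, at these sites, the bracket in \eqref{e:S2} has modulus at least $c(\delta)$ with conditional probability at least $c(\delta)$.

By \eqref{e:nodust}, $1/p_i$ is tight for uniform $i\in I$. So it suffices to find $\delta,c_1>0$ such that, with probability at least $1-C\e$ eventually, at least $c_1\ell$ of the sites $z_i$, $i\in I$, are not flat. This is trivial under (P). From now on assume (R).

\step{Step 2. Paths spread out on flat sites.} Fix $\tau\ge1$, a site $(s,x)$ with $s+\tau\le n$, and two paths $\pi,\pi'$ of length $\tau$ starting there. Let $\mathsf P^\omega(\pi)$ be the quenched probability of $\pi$ for the untilted walk. Let $F$ be the set of sites that $\pi$ and $\pi'$ visit before time $s+\tau$. If these are all flat, the conditional probability of $\pi$ under $\mu_n$, given $\gamma_s=x$, is at most $(1+\delta)^\tau\mathsf P^\omega(\pi)$. The same holds for $\pi'$.

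Resample the sites of $F$ one at a time, in increasing order of time. Flatness depends only on later rows. So if all of $F$ was flat, each resampling changes every value of $u$ by a factor in $[(1+\delta)^{-1},1+\delta]$. In total $\mu_{n,s}(x)=\mathsf P^\omega(s,x)u_s(x)/u_0(0)$ changes by a factor of at most $(1+\delta)^{4\tau}$. The resampled environment is independent of the old weights on $F$. Hence
\[
\E\big[\mu_{n,s}(x)\mu_n(\pi\mid x)\mu_n(\pi'\mid x);\,F\text{ is flat}\big]\le(1+\delta)^{6\tau}\,\E[\mu_{n,s}(x)]\,\E[\mathsf P^\omega(\pi)\mathsf P^\omega(\pi')].
\]
Let $B_s$ be the event that one of $z_s,\dots,z_{s+\tau-1}$ is not flat, and put
\[
q_s:=\mu_n(B_s\mid\gamma_s),\qquad R_s:=\sum_y\mu_n(\gamma_{s+\tau}=y\mid\gamma_s)^2 .
\]
Summing over $x$ and over pairs $\pi,\pi'$ with a common endpoint gives
\begin{equation}\label{e:spread}
\E(R_s-2q_s)_+\le(1+\delta)^{6\tau}r_\tau,\qquad r_\tau:=\E\sum_y\mathsf P^\omega(\tau,y)^2 .
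\end{equation}
Under the annealed law, the difference of two walkers is a Markov chain. It can leave $0$, and away from $0$ it moves as a nondegenerate symmetric random walk. Its return time to $0$ has infinite mean, so $r_\tau\to0$.

\step{Step 3. Conclusion.} Take $D$ as in \eqref{e:nodust}, and let $s$ be uniform among the times with $s,s+\tau\in I$. At most $e^D$ sites have $\mu_{n,s+\tau}(y)>e^{-D}$. With probability at least $1-3\e$ eventually, they carry at least half of the conditional law of $\gamma_{s+\tau}$ given $\gamma_s$. In that case $R_s\ge e^{-D}/4$.

Put $c_0:=e^{-D}/16$. Choose $\tau$ large and then $\delta$ small. By \eqref{e:spread}, $\Q(q_s<c_0)\le4\e$ eventually. So with probability at least $1-8\e$, at least half of these times have $q_s\ge c_0$. By the Markov property, the centered variables $\ind_{B_s}-q_s$ are orthogonal at distance $\tau$ or more, so their average tends to $0$ in probability. Hence, with probability at least $1-9\e$ eventually, at least $c_0\ell/3$ of the events $B_s$ occur. Each site that is not flat accounts for at most $\tau$ of them, and we may take $c_1=c_0/(3\tau)$.
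\end{proof}

\subsection{Proof of Proposition \ref{p:meet}}
Let $J_D$ be the value of $\cN_D$ at the time $t$ marginal of $\mu_n(\cdot\mid\cC^c)$, with $J_D:=0$ if $\rho=1$. These quantities are not changed by a move. Put $\zeta:=(\kappa,(J_D)_{D\ge0})$. Pass to a subsequence along which $(X,\zeta)$ converges in law in $[-\infty,\infty]\times\mathcal P(\R)\times[0,\infty]^{\mathbb N}$, and call the limit law $\Q^\infty$. Since $1/\rho$ is tight, $X>-\infty$ under $\Q^\infty$. By Lemma \ref{l:nd}, $\kappa\ne\delta_0$ under $\Q^\infty$. We must show that $X=\infty$ almost surely.

\step{Step 1. Reversibility.} Fix $n$, $I$, $i$, $\gamma$ and all weights other than $w_{z_i}$. The law of $(w_{z_i},\tilde w)$ is then proportional to $Z_n^{-1}\widehat\P_{e_i}\otimes\widehat\P_{e_i}$. It becomes symmetric after multiplication by
\[
\min\Big\{1,\frac{Z_n}{\tilde Z_n}\Big\}=\min\Big\{1,\frac{1+e^X}{1+e^{X+S}}\Big\}.
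\]
This factor extends to a bounded continuous function on $[-\infty,\infty]\times\R$. By Lemma \ref{l:stab} we may pass to the limit. We find that
\[
\Q^\infty(dx,d\zeta)\,\kappa(ds)\,\min\Big\{1,\frac{1+e^x}{1+e^{x+s}}\Big\}
\]
is invariant under $(x,\zeta,s)\mapsto(x+s,\zeta,-s)$. Restrict to finite $x$ and divide by the invariant function $\min\{(1+e^x)^{-1},(1+e^{x+s})^{-1}\}$. Define the locally finite measure
\[
m_\zeta(dx):=(1+e^x)\,\Q^\infty(dx\mid\zeta),\qquad x\in\R .
\]
Then for almost every $\zeta$, the product $m_\zeta\otimes\kappa$ is invariant under $(x,s)\mapsto(x+s,-s)$.

\step{Step 2. The measure $m_\zeta$ is exponential.} Fix such a $\zeta$ with $m:=m_\zeta\ne0$ and $\kappa\ne\delta_0$. Let $\check\kappa$ be the reflection of $\kappa$. The invariance says that
\[
m(A)\,\kappa(ds)=m(A+s)\,\check\kappa(ds)
\]
for bounded Borel sets $A$. Taking $m(A)>0$ shows that $\kappa$ has a density $\phi$ with respect to $\check\kappa$. Letting $A$ range over intervals with rational endpoints shows that $m(\cdot+s)=\phi(s)m$ for $\check\kappa$-almost every $s$. As $\kappa\ne\delta_0$, there is such an $s\ne0$ with $\phi(s)>0$. Inverting the relation if necessary, we find $s_0>0$ and $\vartheta\in\R$ with
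\[
m(\cdot+s_0)=e^{(1-\vartheta)s_0}m .
\]
Finiteness of $\int(1+e^x)^{-1}m(dx)$ at both ends forces $0<\vartheta<1$. Hence there are $\theta,b>0$, depending on $\zeta$, such that
\begin{equation}\label{e:left}
\Q^\infty(X\le-D\mid\zeta)\ge b\,e^{-(1-2\theta)D}\qquad\text{for all integers }D\ge0 .
\end{equation}

\step{Step 3. Comparison with the cavity estimate.} Suppose that $\Q^\infty(X<\infty)>0$. Then there are constants $\theta\in(0,1/2)$, $b>0$ and $x_0$, and a Borel set $\mathcal Z$ on which \eqref{e:left} holds with these constants, such that $\Q^\infty(\zeta\in\mathcal Z,\,X<x_0)\ge b$. Take a large $D$ from Proposition \ref{p:cav} with this $\theta$ and with $\e=b/2$. Put $H:=(1+e^{x_0})e^{\theta D}$.

Before the limit, $X<x_0$ implies $J_D\le(1-\rho)^{-1}\cN_D(\mu_{n,t})\le(1+e^{x_0})\cN_D(\mu_{n,t})$. The set $\{X<x_0,\,J_D>H\}$ is open, so its $\Q^\infty$-probability is at most $b/2$. Thus $\Q^\infty(\zeta\in\mathcal Z,\,J_D\le H)\ge b/2$. Since $J_D$ is a coordinate of $\zeta$, \eqref{e:left} gives
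\begin{equation}\label{e:lower}
\Q^\infty(X\le-D-1,\ J_D\le H)\ge\tfrac12b^2e^{-(1-2\theta)(D+1)} .
\end{equation}

On the other hand, suppose before the limit that $X<-D$ and $J_D<H+1$. Then $\mu_{n,t}(\gamma_t)\le\rho<e^{-D}$, and $\cN_D(\mu_{n,t})\le J_D+e^D\rho<H+2$. By \eqref{e:light} this has probability at most $e^{-D}(H+2)$. The set is open, so the same bound holds under $\Q^\infty$. Comparing with \eqref{e:lower} gives $e^{2\theta D}\le Ce^{\theta D}$ with $C$ independent of $D$. This fails for large $D$. Hence $X=\infty$ almost surely, and $\rho\to1$ in probability. \qed

\section{The effect of one inserted row}\label{s:row}

Fix $e\in\cR$ and integers $0\le i\le m$ with $m\ge1$. For $0\le s\le n-m$, insert one row with displacement $e$ at time $t=s+i$. Let $\gamma$ be sampled from $\mu_n$ in the original environment, and define
\begin{equation}\label{e:Y}
Y_s:=\frac{Z^+(s,\gamma_s;\,s+m+1,\gamma_{s+m}+e)}{Z(s,\gamma_s;\,s+m,\gamma_{s+m})},\qquad
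\Delta:=\log\frac{Z^+_{n+1}}{Z_n}.
\end{equation}
Thus $\Delta$ is the full effect of the insertion, and $\log Y_s$ is the effect when the path may change only inside the window $[s,s+m]$.

Keep only the paths that take the step $e$ in the new row, and apply Jensen's inequality. This bounds both $\log Y_s$ and $\Delta$ from below by convex combinations of the variables $\log w^+_{t,x}(e)$, with coefficients independent of that row. Hence
\begin{equation}\label{e:neg}
\|(\log Y_s)_-\|_2+\|\Delta_-\|_2\le C,\qquad\E|\Delta|\le C,
\end{equation}
uniformly in all parameters. The second bound uses $\E\Delta=\E\log Z_{n+1}-\E\log Z_n\le\log\E Z_1$. Define
\[
c_n(m,i):=\frac1{n-m+1}\sum_{s=0}^{n-m}\E\log Y_s .
\]

\begin{prop}[The effect is local]\label{p:local}
Let the weights be centered at $v$. Assume that either \textup{(i)} $g(v)<g_1(v)$, or \textup{(ii)} $f=\log\E Z_1$. Then for every $e\in\cR$,
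\[
\sup_{m,i}\ \limsup_{n\to\infty}c_n(m,i)\ge f .
\]
\end{prop}

\subsection{Proof in case (i)}
Choose $n$ uniformly in $(N,2N]$ and $t$ uniformly in $[0,n]$. By \eqref{e:tel}, $\E\Delta\to f$ as $N\to\infty$. By \eqref{e:neg}, removing a bounded number of values of $n$ or of $t$ does not affect the limits below.

\step{Step 1. Uniform integrability.} We claim that
\begin{equation}\label{e:ui}
\lim_{H\to\infty}\limsup_{N\to\infty}\E(\Delta-H)_+=0 .
\end{equation}
Insert a slab of length $\tau$ and displacement $x_\tau$ at time $t$, one row at a time, using the steps that make up $x_\tau$. Let $\Delta_1,\dots,\Delta_\tau$ be the successive effects. For large $\tau$, at least $q_e\tau/2$ of them have displacement $e$. By \eqref{e:ins} and Jensen's inequality,
\[
\sum_k\Delta_k\ge\bar K:=\sum_x\mu_{n,t}(x)\log K(x).
\]
Therefore
\[
\sum_k(\Delta_k-H)_+\le\Big(\sum_k(\Delta_k)_+-H\Big)_+\le\Big(\sum_k\Delta_k-\bar K\Big)+\Big(\bar K+\sum_k(\Delta_k)_--H\Big)_+ .
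\]
As $N\to\infty$, the mean of the first term on the right tends to $\tau f-G_0(\tau,x_\tau)$, which is $o(\tau)$. The mean of the second is at most $C_\tau/H$, by \eqref{e:neg} and the $L^2$ bound on $\log K(x)$. So the left side of \eqref{e:ui} is at most $o(\tau)/(q_e\tau)$. Letting $\tau\to\infty$ proves the claim.

\step{Step 2. The two effects agree.} Take $m=2\ell$ and $i=\ell$, so that $s=t-\ell$. Let $\hat\gamma$ be the path $\gamma$ with the step $e$ inserted at time $t$. Its law has density $e^\Delta\psi$ with respect to $\mu^+_{n+1}$, where
\[
\psi(\pi):=\frac{\ind\{\pi_{t+1}-\pi_t=e\}}{w^+_{t,\pi_t}(e)} .
\]
Given the environment, let $\gamma^+$ be an independent sample from $\mu^+_{n+1}$. Let $\mathcal F$ be the set of pairs of paths that fail to meet in at least one of the intervals $[t-\ell,t]$ and $[t+1,t+\ell+1]$. The new row is independent of $\gamma$, so for every $H>0$,
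\[
\P\big((\hat\gamma,\gamma^+)\in\mathcal F\big)\le\P\big(w(e)<1/H\big)+\P(e^\Delta>H)+H^2\,\E\big[\mu^+_{n+1}\otimes\mu^+_{n+1}(\mathcal F)\big].
\]
By Proposition \ref{p:meet} and \eqref{e:neg}, the left side tends to $0$ as $N\to\infty$ and then $\ell\to\infty$.

Outside $\mathcal F$, exchange the parts of the two paths before their last meeting in the first interval, and also the parts after their first meeting in the second. This involution preserves the product of the weights and the value of $\psi$ on the first path. It exchanges the positions of the two paths at times $t-\ell$ and $t+\ell+1$. So the quenched laws of these pairs of positions, under $\hat\gamma$ and under $\gamma^+$, differ in total variation by at most the quenched probability of $\mathcal F$. On the support of the first law, the ratio of the second to the first is $Y_se^{-\Delta}$. Hence
\[
\E\big|Y_se^{-\Delta}-1\big|\le2\,\P\big((\hat\gamma,\gamma^+)\in\mathcal F\big),
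\]
and $\log Y_s-\Delta\to0$ in probability in the same double limit. By \eqref{e:neg},
\[
\E\log Y_s\ge\E\min\{\log Y_s,H\}=\E\Delta-\E(\Delta-H)_++o(1).
\]
Together with \eqref{e:ui}, this gives $\liminf_{\ell}\liminf_N\avg_Nc_n(2\ell,\ell)\ge f$. \qed

\subsection{Proof in case (ii)}
Divide all weights by $e^f$. This lowers $\log Y_s$ by $f$, so we may assume that $f=0$ and $\E Z_1=1$. The \textbf{spine measure} is the probability measure $\widehat\Q_n(dw,\gamma):=\mathsf w(\gamma)\P(dw)$. Under it, the variables
\[
\xi_t:=\big(\gamma_{t+1}-\gamma_t,\ (w_{t,\gamma_t+x})_{x\in\Z^d}\big),\qquad0\le t<n,
\]
are iid. Write $\widehat\E$ for expectation under the spine measure.

\step{Step 1. Passing to the spine.} The law $\P(dw)\mu_n(\gamma)$ has relative entropy $-\E\log Z_n=o(n)$ with respect to $\widehat\Q_n$. Relative entropy with respect to a product measure is superadditive over disjoint blocks. By Pinsker's inequality, the law of $(\xi_s,\dots,\xi_{s+m-1})$ at a uniformly chosen $s$ therefore converges in total variation to its law under the spine measure.

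The variable $Y_s$ is a function of this block and of an independent row. Let $Y_{m,i}$ denote it when the block has the spine law. By \eqref{e:neg} and truncation from above,
\begin{equation}\label{e:tospine}
\liminf_{n\to\infty}c_n(m,i)\ge\widehat\E\log Y_{m,i}.
\end{equation}

\step{Step 2. The likelihood of the spine is small.} Put $L_m:=\log Z_m(\gamma_m)$ and $H_m:=\widehat\E L_m$. By \eqref{e:AB}, $\sum_y\E Z_m(y)^\theta\ge1$ for $\theta<1$, and equality holds at $\theta=1$. Differentiating from the left gives $H_m\le0$. Also
\[
\widehat\Q_m(L_m\le-u)=\sum_y\E\big[Z_m(y);Z_m(y)\le e^{-u}\big]\le C_0m^de^{-u},\qquad\widehat\E e^{aL_m}\le\E Z_m^{1+a}\le C^m .
\]
Put $\bar L_m:=L_m+\log(C_0m^d)$. It follows that, for $m\ge2$ and every $r<\infty$,
\begin{equation}\label{e:L}
\|(\bar L_m)_-\|_r\le C_r,\qquad\widehat\E(\bar L_m)_+\le C\log m,\qquad\|(\bar L_m)_+\|_2\le Cm .
\end{equation}
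In particular $-C\log m\le H_m\le0$, so $\limsup_m(H_{m+1}-H_m)\ge0$.

\step{Step 3. Averaging over the position of the row.} Under $\widehat\Q_{m+1}$, the variables
\[
\psi_i:=\ind\{\gamma_{i+1}-\gamma_i=e\}/w_{i,\gamma_i}(e),\qquad0\le i\le m,
\]
are iid and nonnegative, with mean $1$ and $\widehat\E\psi_i^{1+a}=\E w(e)^{-a}<\infty$. The measure $\psi_i\,\widehat\Q_{m+1}$ is exactly the law obtained from $\widehat\Q_m$ by inserting an independent row, and the step $e$, at time $i$. Hence $\widehat\E\log Y_{m,i}=\widehat\E[\psi_iL_{m+1}]-H_m$. With $\Sigma:=\sum_i(\psi_i-1)$, this gives
\begin{equation}\label{e:avg}
\frac1{m+1}\sum_{i=0}^m\widehat\E\log Y_{m,i}=H_{m+1}-H_m+\frac{\widehat\E[\bar L_{m+1}\Sigma]}{m+1}.
\end{equation}
We claim that $\widehat\E[\bar L_{m+1}\Sigma]\ge-o(m)$. The law of large numbers in $L^{1+a}$ gives $\|\Sigma\|_{1+a}=o(m)$. So $\widehat\E[(\bar L_{m+1})_-\Sigma_+]=o(m)$ by \eqref{e:L} and H\"older's inequality.

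Next put $\delta:=(\log m)^{-2}$. Truncate the $\psi_i$ at $C\delta^{-1/a}$ and apply Hoeffding's inequality. This gives $\widehat\Q_{m+1}(\Sigma<-\delta m)\le e^{-\sqrt m}$ for large $m$. Since $\Sigma\ge-(m+1)$, \eqref{e:L} yields
\[
\widehat\E\big[(\bar L_{m+1})_+\Sigma_-\big]\le C\delta m\log m+Cm^2e^{-\sqrt m/2}=o(m).
\]
The claim follows. Thus \eqref{e:avg} has nonnegative limit superior, and \eqref{e:tospine} completes the proof. \qed

\section{Proofs of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:gen}]
\textbf{Step 1. A corner gives a linear piece of $f$.} Suppose that $g$ has two distinct supergradients at $v\in U^\circ$. We claim that, after a tilt, the weights are centered at $v$, one of the conditions (i), (ii) of Proposition \ref{p:local} holds, and there is $h\ne0$ with
\begin{equation}\label{e:flat}
f(h)=f+h\cdot v,\qquad\frac{d}{ds}f(sh)\Big|_{s=0}=h\cdot v .
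\end{equation}

If $g(v)<g_1(v)$, tilt so that the two supergradients become $\pm h$. By Lemma \ref{l:basic}(c), $f(sh)=f+s\,h\cdot v$ for $|s|\le1$. This gives \eqref{e:flat}, and (i) holds.

If $g(v)=g_1(v)$, tilt so that $v$ maximizes $g_1$. It then maximizes $g$ as well. By Lemma \ref{l:basic}(b), $f\le\log\E Z_1\le g_1(v)=f$, so (ii) holds. For all $\lambda$,
\[
f+\lambda\cdot v\le f(\lambda)\le\log\sum_ee^{\lambda\cdot e}\,\E w(e),
\]
with equality at $\lambda=0$. The right side is smooth, so $\nabla f(0)=v$. By assumption $g$ has a supergradient $-h\ne0$ at $v$, and then $f(h)=f+h\cdot v$. This proves the claim.

The convex functions $s\mapsto n^{-1}\E\log Z_n$, computed with tilt $sh$, converge to $f(sh)$. By \eqref{e:flat} their derivatives at $0$ converge too. So for $\gamma$ sampled from $\mu_n$,
\begin{equation}\label{e:vel}
\E[h\cdot\gamma_n]=n\,h\cdot v+o(n).
\end{equation}

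\step{Step 2. Inserting rows at low density.} Since $v\in U^\circ$, there is $e\in\cR$ with $\delta:=h\cdot(e-v)>0$. Fix $m$ and $i$. Let $s_1<\dots<s_j$ be the elements of $[0,n-m]$ in one residue class modulo $m$. Insert a row with displacement $e$ at each time $s_k+i$.

Consider the partition function of length $n+j$ in the new environment, tilted by $h$. Decompose it according to the positions of the path at the ends of the $j$ windows and at the final time. Keeping the positions that correspond to paths of the original environment, we see that it is at least
\[
Z_n\sum_\gamma\mu_n(\gamma)\,e^{h\cdot(\gamma_n+je)}\prod_{k=1}^jY_{s_k}(\gamma).
\]
Here $Y_{s_k}$ depends only on the original environment, the path and the $k$th new row, and has the same law as in \eqref{e:Y}. The new environment is iid, so the expected logarithm of its tilted partition function is at most $(n+j)f(h)$. Jensen's inequality gives
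\[
(n+j)f(h)\ge\E\log Z_n+\E[h\cdot\gamma_n]+j\,h\cdot e+\sum_k\E\log Y_{s_k}.
\]
By \eqref{e:flat} and \eqref{e:vel}, this becomes $\sum_k\E\log Y_{s_k}\le j(f-\delta)+o(n)$. Summing over the residue classes, we obtain
\[
\limsup_{n\to\infty}c_n(m,i)\le f-\delta\qquad\text{for all }m,i .
\]
This contradicts Proposition \ref{p:local}. So $g$ is differentiable on $U^\circ$. Being concave, it is continuously differentiable.

\step{Step 3. Strict convexity.} Suppose, after a tilt, that $f(h)+f(-h)=2f$ with $h\ne0$. Let $y_n$ maximize $G_0(n,\cdot)$, and pass to a subsequence along which $y_n/n\to v\in U$. If $v\in U^\circ$, then $g(v)=f$. Both inequalities $f(\pm h)\ge g(v)\pm h\cdot v$ are then equalities. So $\pm h$ are supergradients of $g$ at $v$, which is impossible by Step 2.

If $v\in\partial U$, take a supporting hyperplane of $U$ at $v$ and a step $e$ not on it. Put $j:=\lfloor\e n\rfloor$. Every path to $(n+j,y_n+je)$ uses the step $e$ at most $j+o(n)$ times. For each set of $j$ times, consider the total weight of those paths that take the step $e$ at all these times. By Jensen's inequality, its expected logarithm is at least $G_0(n,y_n)+j\,\E\log w(e)$. Each path is counted for at most $\binom{j+o(n)}{j}=e^{o(n)}$ of the sets. Using Jensen's inequality once more,
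\[
(n+j)f\ge G_0(n+j,y_n+je)\ge nf+j\,\E\log w(e)+\log\binom{n+j}{j}-o(n).
\]
Thus $f\ge\E\log w(e)+\log(1/\e)$, which fails for small $\e$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:poly}]
By Lemma \ref{l:basic}(a) and the Borel--Cantelli lemma, almost surely $\max_y|\log Z_n(y)-G_0(n,y)|=o(n)$. So the almost sure limits in the introduction exist and are given by $g$ and $f(\lambda)$. For Theorem \ref{t:main} take $w=\omega$, which satisfies (R). Then $I_q=-g$ and $\Lambda_q(\lambda)=f(\lambda)$. For Theorem \ref{t:poly} take $w_{t,x}(e)=p(e)e^{\beta\eta_{t,x}}$, which satisfies (P). In both cases Theorem \ref{t:gen} applies.
\end{proof}

\section*{Glossary}
\begin{center}
\begin{tabular}{lll}
\toprule
$I_q$, $\Lambda_q$ & Quenched rate function and its dual & Eq.~\eqref{e:Iq}\\
$Z_n$, $\mu_n$, $\mu_{n,t}$ & Partition function, path measure, marginal & Sec.~\ref{s:pre}\\
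$g_\theta$, $g$, $f(\lambda)$ & Shape functions and free energy & Sec.~\ref{s:pre}\\
$w^+$, $Z^+$ & Environment and weights after an insertion & Sec.~\ref{s:ins}\\
$\cN_D$ & Count of sites, truncated at mass $e^{-D}$ & Sec.~\ref{s:cav}\\
$\cC$, $\rho$, $X$ & Corridor, its mass and its log-odds & Sec.~\ref{s:meet}\\
$\kappa$ & Law of the change in $X$ under a move & Sec.~\ref{s:meet}\\
$Y_s$, $\Delta$ & Local and full effects of one row & Eq.~\eqref{e:Y}\\
$\widehat\Q_n$ & Spine measure & Sec.~\ref{s:row}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
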